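\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Failure of small energy regularity and partial regularity for harmonic maps on convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth convex graphs over $\R^3$ and $\R^4$, of arbitrarily small slope, that carry nonconstant harmonic maps of finite energy into the round sphere $S^3$. Consequently, in every dimension $n\ge3$, the small energy estimate for harmonic maps is not uniform under lower bounds on sectional curvature and volume. We also show that the Evans--Bethuel theorem fails on Alexandrov spaces: in every dimension $n\ge4$ there is a closed Alexandrov space of nonnegative curvature carrying a stationary harmonic map, into a smooth closed manifold, that is discontinuous on a set of positive volume.
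\end{abstract}

\section{Introduction}

The domains in this paper are convex hypersurfaces of $\R^{n+1}$, $n\ge3$, with their induced metrics, and products of these with flat factors. A basic example is the graph of a smooth convex function $f:\R^n\to\R$, which we identify with $\R^n$ endowed with
$$g_f=dx^2+df\otimes df .$$
This metric is complete and has nonnegative sectional curvature. If $|\nabla f|\le\eta$, it lies between $dx^2$ and $(1+\eta^2)dx^2$, so the volume of every ball is almost Euclidean when $\eta$ is small. The target $(N,h)$ is a smooth closed Riemannian manifold, and $S^k$ denotes the round unit sphere.

We ask whether the regularity theory of non-minimizing harmonic maps survives when the domain is controlled only by lower bounds on its sectional curvature and its volume, as it is on an Alexandrov space.

To formulate the question, let $M$ be a smooth manifold with a continuous Riemannian metric $g$. Embed $N$ smoothly in some $\R^k$, with nearest point projection $\pi_N$. For $u\in H^1_{\rm loc}(M,N)$ set
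$$E(u,\Omega)=\int_\Omega|\nabla u|^2\,dv_g,\qquad |\nabla u|^2=\tr_g u^*h,\qquad E(u)=E(u,M).$$
We write $B_r=\{x\in\R^n:|x|<r\}$.

\begin{definition}
A map $u$ of finite energy is \emph{weakly harmonic} if $\frac{d}{dt}\big|_{t=0}E(\pi_N(u+t\chi))=0$ for all $\chi\in C_c^\infty(M,\R^k)$.
\end{definition}

\begin{definition}
A weakly harmonic map $u$ is \emph{stationary} if the function $t\mapsto E(u\circ\Phi_t)$ is differentiable at $t=0$, with derivative zero, for every smooth family of diffeomorphisms $\Phi_t$ of $M$ that equal the identity outside a fixed compact set and satisfy $\Phi_0=\id$.
\end{definition}

On a smooth domain there are two basic results. Schoen \cite{S} proved that, for a smooth metric on $\overline{B_1}$, there are $\epsilon_0,C>0$ such that every smooth harmonic map satisfies
\begin{equation}\label{schoen}
E(u,B_1)\le\epsilon_0\quad\Longrightarrow\quad \sup_{B_{1/2}}|\nabla u|^2\le C\,E(u,B_1).
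\end{equation}
Evans \cite{E} and Bethuel \cite{B} proved that a stationary harmonic map is smooth outside a closed set of zero $\mathcal H^{n-2}$-measure. Both results rest on the monotonicity of $r^{2-n}E(u,B_r)$, whose proof needs more than a lower curvature bound. By Rivi\`ere \cite{R}, weak harmonicity alone gives no partial regularity.

On Alexandrov spaces much is known for minimizers. Lin \cite{L1} showed that they are H\"older continuous outside a closed set of dimension at most $n-3$; see also Shi \cite{Shi}. Ge--Jiang--Zhang \cite{GJZ} proved that all continuous weakly harmonic maps on such spaces are locally Lipschitz, and Zhang--Zhu \cite{ZZ} obtained full Lipschitz regularity for nonpositively curved targets. These works leave open whether \eqref{schoen} and the Evans--Bethuel theorem extend to this setting. We show that neither does.

Our first result concerns smooth domains. The monotonicity formula forces every harmonic map of finite energy on $\R^n$, $n\ge3$, to be constant. By Schoen--Yau \cite{SY}, the same holds on complete noncompact manifolds of nonnegative Ricci curvature if the target has nonpositive curvature. In contrast, we have

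\begin{theorem}\label{thm1}
Let $n\in\{3,4\}$ and $\eta>0$. There are a smooth convex function $f:\R^n\to\R$ with $|\nabla f|\le\eta$ and a nonconstant smooth harmonic map $u:(\R^n,g_f)\to S^3$ of finite energy.
\end{theorem}

\begin{corollary}\label{cor1}
For every $n\ge3$ there are smooth convex functions $f_i:\R^n\to\R$ and smooth harmonic maps $u_i:(\R^n,g_{f_i})\to S^3$ such that
$$\sup|\nabla f_i|\to0,\qquad E(u_i,B_1)\to0,\qquad \osc_{B_{1/i}}u_i\ge1 .$$
\end{corollary}

Thus \eqref{schoen} fails to be uniform even for a fixed round target, nonnegative sectional curvature, and volume ratios tending to one. Minimal submanifolds behave differently. On the same manifolds they satisfy a uniform Sobolev inequality, and none of them is closed (Brendle \cite{Br}).

Our second result concerns a single map on a single Alexandrov space. For metrics that are continuous, or merely VMO, Ishizuka--Wang \cite{IW} proved partial regularity under an assumed quasi-monotonicity inequality. For smooth domains, Jiang--Li--Yu \cite{JLY} recently constructed stationary harmonic maps with singular sets of dimension $n-2$, necessarily of zero $\mathcal H^{n-2}$-measure. On convex hypersurfaces we obtain arbitrary closed nowhere dense singular sets.

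\begin{theorem}\label{thm2}
Let $n\in\{3,4\}$, and let $K\subset S^n$ be a nonempty compact set with empty interior. There exist a $C^1$ embedding $X$ of $S^n$ onto the boundary of a convex body in $\R^{n+1}$, with induced metric $g\in C^0\cap W^{1,1}$, a smooth metric $h$ on $N=S^n\times S^3$, and a weakly harmonic map $u:(S^n,g)\to(N,h)$ such that
\begin{itemize}
\item[(i)] $X$ and $u$ are smooth on $S^n\setminus K$, and no representative of $u$ is continuous at any point of $K$;
\item[(ii)] $u$ is the strong $H^1$-limit of smooth harmonic maps $(S^n,g^{(m)})\to(N,h^{(m)})$, where the $g^{(m)}$ are smooth metrics of nonnegative sectional curvature, $g^{(m)}\to g$ uniformly, and $h^{(m)}\to h$ smoothly;
\item[(iii)] if $n=4$, then $u$ is stationary.
\end{itemize}
One may take $X$ arbitrarily $C^1$-close to the standard embedding, and $h$ arbitrarily $C^\infty$-close to the product metric.
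\end{theorem}

\begin{corollary}\label{cor2}
For every $n\ge4$ there is a closed smooth $n$-manifold with a continuous metric, which is an Alexandrov space of nonnegative curvature, carrying a stationary harmonic map into a smooth closed manifold that is discontinuous on a set of positive $\mathcal H^n$-measure.
\end{corollary}

In particular, the quasi-monotonicity hypothesis of \cite{IW} cannot be replaced by stationarity. Note that the target metric in Theorem \ref{thm2} is part of the construction, and that we do not assert stationarity when $n=3$.

The maps in Theorem \ref{thm1} are vortex rings. We seek them in the form $(m_1,m_2,m_3e^{i\omega\vartheta})$, where $\vartheta$ is an angular variable and $\omega$ is a large integer. Such a phase winding along a vortex core is familiar from superconducting strings \cite{W}. It reduces the Dirichlet energy to a planar easy-plane energy of the type studied by Hang--Lin \cite{HL}, whose vortices have size $1/\omega$ and energy of order $\log\omega$.

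Three difficulties must be overcome. First, a vortex ring tends to shrink. We hold it open by a ridge of the hypersurface, using the fact that positive curvature repels vortices (Vitelli--Turner \cite{VT}; see also \cite{Ch}). A reflection symmetry prevents the ring from slipping around the ridge. As in Kohn--Sternberg \cite{KS} and Montero--Sternberg--Ziemer \cite{MSZ}, we minimize under constraints and show that they are inactive. The lower bound uses the $H^{1/2}$-norm of a trace, in the spirit of Alberti--Bouchitt\'e--Seppecher \cite{ABS}. Second, we must exclude singularities on the singular orbits of the symmetry group. Third, for Theorem \ref{thm2}, infinitely many rings must be inserted without interacting. We cut off their tails and absorb the errors in the target metric, by a localized version of the metric correction of Jiang--Li--Yu \cite[Theorem 2.1]{JLY}.

In \S2 we construct the convex graph. In \S3 we trap the vortex ring. In \S4 we show that it is smooth and prove Theorem \ref{thm1}. In \S5 we insert one ring into a small cap of the sphere, and in \S6 we prove Theorem \ref{thm2}.

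\section{A convex graph with a ridge}

In this section we set up the symmetries and build the model domain. From now on $n\in\{3,4\}$, unless stated otherwise.

If $n=3$, write $x=(x',\xi)\in\C\times\R$ and put
$$s=|x'|,\qquad \vartheta=\arg x',\qquad w=s,\qquad Q=\{(s,\xi):s>0\}.$$
If $n=4$, write $x=(x',x'')\in\C^2$ and put
$$s=\frac{|x'|+|x''|}{\sqrt2},\quad \xi=\frac{|x'|-|x''|}{\sqrt2},\quad \vartheta=\arg x'+\arg x'',\quad w=s^2-\xi^2,\quad Q=\{|\xi|<s\}.$$
In both cases $|x|^2=s^2+\xi^2$. We set $p=|\nabla\vartheta|^2$, so that $p=w^{-2}$ if $n=3$ and $p=4|x|^2w^{-2}$ if $n=4$.

Let $G\subset O(n)$ be the compact group generated by
\begin{itemize}
\item the torus $\mathbb T$ of rotations of the complex coordinates;
\item simultaneous conjugation of the complex coordinates;
\item the reflection $\xi\mapsto-\xi$, which for $n=4$ is the interchange of $x'$ and $x''$.
\end{itemize}
The points of $Q$ parametrize the principal orbits of $\mathbb T$, and the singular orbits form the set $\{w=0\}$. If $f$ is $G$-invariant, then $g_f$ is the orthogonal sum of the metric
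$$\hat g_f=ds^2+d\xi^2+df^2$$
on $Q$ and the Euclidean metric of the orbits. The volume of a principal orbit is $w$ times a dimensional constant.

Fix a smooth even convex function $\varphi\ge0$ on $\R$ that is constant near $0$ and equals $|y|$ for $|y|\ge1$. Put $\varphi_\ell(y)=\ell\varphi(y/\ell)$.

\begin{lemma}\label{model}
Given $0<\eta<1/10$, there are constants $\beta\in(0,1)$, $\delta\in(0,1/5)$ and $w_\pm>0$, with $w_+=(1+\beta/4)w_-$, for which the following holds. For every large integer $\omega$, with $d=\omega^{-1/2}$, there is a smooth convex $G$-invariant function $F:\R^n\to\R$ such that
\begin{itemize}
\item[(i)] $F=0$ on $B_{1/10}$, $|\nabla F|\le\eta$, and $\sup|D^2F|<\infty$;
\item[(ii)] an open subset of $Q\cap B_2$ has a conformal coordinate $z$ with range $D=\{|z|<5\delta\}$, in which $\operatorname{Im}z$ has the sign of $\xi$ and
\begin{equation}\label{conf}
\hat g_F=\lambda^2|dz|^2,\qquad \lambda\ge\max\{|z|,d\}^{-\beta}\ge1;
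\end{equation}
\item[(iii)] $w_-\le w\le w_+$ and $p\ge1/2$ on $D$; the functions $s$ and $w$ increase strictly along the real axis; and the map $z\mapsto(s,\xi)$ does not depend on $\omega$ where $|z|\ge d$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tan\theta=\eta/2$, and let $\kappa,\ell\in(0,1)$. Consider the tilted and smoothed circular cone in $\R^3$ consisting of the points
$$\big(1+a\cos\theta-b\sin\theta,\ \xi,\ a\sin\theta+b\cos\theta\big),\qquad b=\kappa\varphi_\ell(\varrho),\quad \varrho=\sqrt{a^2+\xi^2},$$
with $(a,\xi)\in\R^2$. Fix $\kappa=\kappa(\eta)$ small. Then this surface is the graph of a smooth convex function $F_0(s,\xi)$, even in $\xi$ and with bounded Hessian, such that
$$|\nabla F_0-(\eta/2,0)|\le\eta/100\ \text{ on }\R^2,\qquad |F_0-\eta(s-1)/2|\le\eta/20\ \text{ if } s^2+\xi^2\le4 .$$

Define $\tilde s(x)$ and $\tilde\xi(x)$ like $s$ and $\xi$, but with $|x'|$ and $|x''|$ replaced by $\varphi_{1/10}(|x'|)$ and $\varphi_{1/10}(|x''|)$. Since $\partial_sF_0>|\partial_\xi F_0|$, the function $F_0(\tilde s,\tilde\xi)$ is smooth and convex on $\R^n$, and its gradient is bounded by $\eta$. It is less than $-\eta/3$ on $B_{1/10}$. On the set $(s-1)^2+\xi^2<1/100$ it equals $F_0(s,\xi)$ and exceeds $-\eta/6$. Choose a smooth convex function $\Lambda$ that vanishes on $(-\infty,-\eta/3]$ and has slope one on $[-\eta/6,\infty)$, and put $F=\Lambda(F_0(\tilde s,\tilde\xi))$. This gives (i). On the set $(s-1)^2+\xi^2<1/100$, the metric $\hat g_F$ is that of the smoothed cone, namely
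$$\big(1+\kappa^2\varphi_\ell'(\varrho)^2\big)d\varrho^2+\varrho^2\big(d\arg(a+i\xi)\big)^2 .$$

Define $\beta$ by $(1-\beta)^{-1}=\sqrt{1+\kappa^2}$, and take $\ell=d^{1-\beta}$. Let $\arg z=\arg(a+i\xi)$, and let $|z|$ be the function of $\varrho$ given by
$$\frac{d\log|z|}{d\log\varrho}=\sqrt{1+\kappa^2\varphi_\ell'(\varrho)^2},\qquad |z|=\varrho^{1/(1-\beta)}\ \text{ for }\varrho\ge\ell .$$
Then $z$ is a smooth conformal coordinate, with $\lambda=\varrho/|z|$. This function is nonincreasing in $\varrho$ and equals $|z|^{-\beta}$ for $|z|\ge d$, which proves \eqref{conf}.

Finally, $|(s,\xi)-(1,0)|\le C\max\{|z|,d\}^{1-\beta}$, and at $(1,0)$ we have $w=1$ and $p\ge1$. Fix $w_-<1<w_+$ with the stated ratio, and then fix $\delta$ small. This gives the bounds in (iii). On the real axis $s=1+a\cos\theta-\kappa\varphi_\ell(a)\sin\theta$ and $w=s^{n-2}$ are increasing functions of $a$. For $|z|\ge d$ we have $\varphi_\ell(\varrho)=\varrho$, so that $(s,\xi)$ does not involve $\omega$.
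\end{proof}

\section{Trapping a vortex ring}

This section produces a stationary harmonic map on any symmetric graph containing the model. We fix $\eta$. Constants may depend on $\eta$, but not on $\omega$, and we write $L=\log\omega$.

Let $G$ act on $\R^4=\R\times\R\times\C$ as follows. A rotation that increases $\vartheta$ by $\vartheta_0$ multiplies the last coordinate by $e^{i\omega\vartheta_0}$. Conjugation conjugates the last coordinate. The reflection changes the sign of the second coordinate. The fixed vectors of this action are the multiples of $e_1=(1,0,0)$.

\begin{theorem}\label{exist}
There are $\omega_0$ and $C$, depending only on $\eta$, with the following property. Let $\omega\ge\omega_0$ and $3\le R\le\infty$. Let $f$ be a smooth $G$-invariant function on $\overline{B_R}$ such that $f-F$ is constant on $B_3$. Then there is a $G$-equivariant stationary harmonic map $u:(B_R,g_f)\to S^3$ such that
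\begin{equation}\label{props}
E(u)\le CL,\qquad \osc_{B_2}u_1\ge1,\qquad u_2\ge0\ \text{ and }\ u_2\not\equiv0\ \text{ on }\{\xi>0\}.
\end{equation}
\end{theorem}

Here the oscillation is the essential one. We first isolate a one-dimensional estimate. Given an interval $J$, a measurable function $\psi:J\to[0,\pi]$ and $0<\sigma<1/10$, put
$$S_+=\{\psi<\sigma\},\qquad S_-=\{\psi>\pi-\sigma\},\qquad S_0=J\setminus(S_+\cup S_-),$$
$$\mathcal N_J(\tau)=\iint_{J\times J}(\tau-|y-y'|)_+\,|\psi(y)-\psi(y')|^2\,dy\,dy' .$$

\begin{lemma}\label{window}
If $|S_0|\le\sigma\tau$ and $|S_\pm|\ge3\tau/\sigma$, then $\mathcal N_J(\tau)\ge(\pi^2/3-C_0\sigma)\tau^3$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
For those $y$ with $(y,y+\tau)\subset J$, let $a_\pm(y)=|S_\pm\cap(y,y+\tau)|$. These functions are $1$-Lipschitz, and $a_++a_-\ge(1-\sigma)\tau$. By Fubini's theorem,
$$\mathcal N_J(\tau)\ge2(\pi-2\sigma)^2\int a_+a_-\,dy .$$
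If $a_+\ge\sigma\tau$ everywhere, then $\int a_+a_-\ge\sigma\tau^2(|S_-|-2\tau)\ge\tau^3$. The same holds if $a_-\ge\sigma\tau$ everywhere. In the remaining case $a_+$ takes every value between $\sigma\tau$ and $(1-2\sigma)\tau$, and so
$$\int a_+a_-\,dy\ge\int_{\sigma\tau}^{(1-2\sigma)\tau}a\big((1-\sigma)\tau-a\big)\,da\ge\Big(\frac16-C\sigma\Big)\tau^3 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
\noindent{\it Step 1. The constrained problem.}
The equivariant maps of finite energy are the maps
$$u=(m_1,m_2,m_3e^{i\omega\vartheta}),\qquad m=m(s,\xi)\in S^2,$$
with $m_1,m_3$ even and $m_2$ odd in $\xi$, for which
$$I(m)=\int_{Q^+}\big(|\nabla m|^2+\omega^2p\,m_3^2\big)\,w\,dv_{\hat g_f}<\infty,\qquad Q^+=Q\cap B_R\cap\{\xi>0\}.$$
No condition is needed on the singular orbits, since they have zero capacity. The energy $E(u)$ equals $I(m)$ times a dimensional constant. Let $D^+$ be the upper half of $D$. In the coordinate $z$, with Lebesgue measure,
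\begin{equation}\label{Ilower}
I(m)\ge\int_{D^+}\Big(|\nabla m|^2+\frac12\omega^2\lambda^2m_3^2\Big)w .
\end{equation}
On the real axis of $D$ consider the intervals
$$J_1=(-2\delta,-\delta),\qquad J_2=(-d,d),\qquad J_3=(2\delta,3\delta),\qquad J=(-2\delta,3\delta).$$
We minimize $I$ subject to the following constraints on the trace of $m_1$:
\begin{equation}\label{constr}
\int_{J_1}m_1\le0,\qquad \int_{J_2}m_1\le0,\qquad \int_{J_3}m_1\ge0 .
\end{equation}

A competitor is given by a vortex at the point $z=\delta$, which we also write as $(s_0,0)$. Choose a function $\phi$ on $\overline{Q^+}\setminus\{(s_0,0)\}$, independent of $\omega$ and Lipschitz away from $(s_0,0)$, such that
\begin{itemize}
\item $\phi=\arg(z-\delta)$ for $|z-\delta|<\delta/2$;
\item $\phi=\pi$ on $\{\xi=0,\ s<s_0\}$;
\item $\phi=0$ on $\{\xi=0,\ s>s_0\}$ and outside $B_2$.
\end{itemize}
Let $m=(\cos\phi,\sin\phi,0)$ outside the core $|z-\delta|<1/\omega$. In the core let
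$$m=(\sin\varsigma\cos\phi,\ \sin\varsigma\sin\phi,\ \cos\varsigma),\qquad \varsigma=\tfrac{\pi}{2}\,\omega|z-\delta| .$$
This map satisfies \eqref{constr}. The core and the region outside $|z-\delta|<\delta/2$ contribute $O(1)$ to $I$. Hence
\begin{equation}\label{upper}
\inf I\le\pi w(\delta)L+C,
\end{equation}
where $w(y)$ denotes the value of $w$ at $z=y$.

The constraints are closed under weak $H^1_{\rm loc}$-convergence, so there is a minimizer $m$. Replacing $m_2$ by $|m_2|$ on $Q^+$, we may assume that $m_2\ge0$ there.

\smallskip
\noindent{\it Step 2. The trace is almost two-valued.}
Let $\psi=\arccos m_1$. This is the distance from $m$ to $(1,0,0)$ in $S^2$, so $|\nabla\psi|\le|\nabla m|$. On the real axis $m_2=0$, and thus $|m_3|=\sin\psi$ there. Define $S_\pm,S_0\subset J$ as above, with $\sigma=\sigma(\eta)$ to be fixed below.

For an interval $J'$ and $\epsilon>0$ we have the elementary trace inequality
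$$\int_{J'}m_3^2\le\epsilon\int_{J'\times(0,\epsilon)}\big(|\nabla m_3|^2+2\epsilon^{-2}m_3^2\big).$$
Apply it first with $J'=J$ and $\epsilon=1/\omega$. Apply it next with $J'=J_2$ and $\epsilon=d^\beta/\omega$, noting that $\lambda\ge(2d)^{-\beta}$ on the corresponding rectangle. By \eqref{Ilower} and \eqref{upper} we obtain
\begin{equation}\label{bad}
|S_0|\le C_\sigma L\,\omega^{-1},\qquad |S_0\cap J_2|\le C_\sigma L\,\omega^{-1-\beta/2}.
\end{equation}
In particular $|S_0|=o(d)$ as $\omega\to\infty$. Since $m_1>\cos\sigma$ on $S_+$ and $m_1<-\cos\sigma$ on $S_-$, it follows that for large $\omega$
\begin{equation}\label{phases}
\int_{J_i}m_1\le0\ \Rightarrow\ |S_-\cap J_i|\ge\tfrac13|J_i|,\qquad
\int_{J_i}m_1\ge0\ \Rightarrow\ |S_+\cap J_i|\ge\tfrac13|J_i| .
\end{equation}

\smallskip
\noindent{\it Step 3. The constraints are inactive.}
For $v\in H^1(\R^2_+)$ one has
$$\int_{\R^2_+}|\nabla v|^2\ge\frac1{2\pi}\iint_{\R\times\R}\frac{|v(y)-v(y')|^2}{|y-y'|^2}\,dy\,dy'.$$
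Also $|y|^{-2}=6\int_0^\infty(\tau-|y|)_+\tau^{-4}d\tau$. Let $J'\subset J$ be an interval, and let $\mathcal O\subset D$ be a fixed neighborhood of $\overline{J'}$. Take $v=\chi\psi$, where $\chi\in C_c^\infty(\mathcal O)$, $0\le\chi\le1$, and $\chi=1$ on $J'$. Since $\psi$ is bounded and has Dirichlet integral $O(L)$, we get
\begin{equation}\label{half}
\int_{\mathcal O\cap D^+}|\nabla\psi|^2\ge\frac3\pi\int_0^\infty\mathcal N_{J'}(\tau)\frac{d\tau}{\tau^4}-C_{\mathcal O}\sqrt L .
\end{equation}
A range $\tau_1\le\tau\le\tau_2$ on which Lemma \ref{window} applies contributes at least $c_\sigma\log(\tau_2/\tau_1)$ to the right side, where $c_\sigma=\pi-3C_0\sigma/\pi$. Fix $\sigma$ so small that
\begin{equation}\label{sigma}
c_\sigma w(3\delta/2)>\pi w(\delta),\qquad c_\sigma(1+\beta/2)\,w_->\pi w_+ .
\end{equation}
Suppose that equality holds in one of the constraints. We distinguish three cases. In each of them the hypotheses of Lemma \ref{window} follow from \eqref{bad} and \eqref{phases}, for large $\omega$.

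(a) $\int_{J_3}m_1=0$. The lemma applies to $J_3$ for $L^2/\omega\le\tau\le1/L$. Choose a neighborhood $\mathcal O$ of $\overline{J_3}$ on which $w\ge w(3\delta/2)$. Then \eqref{half} gives $I(m)\ge c_\sigma w(3\delta/2)L-o(L)$.

(b) $\int_{J_2}m_1=0$. The lemma applies to $J_2$ for $L^2\omega^{-1-\beta/2}\le\tau\le d/L$. By the first and third constraints, it applies to $J$ for $d\le\tau\le1/L$. The two ranges are disjoint, and their logarithmic lengths add up to $(1+\beta/2)L-o(L)$. Since $\mathcal N_J\ge\mathcal N_{J_2}$, we get $I(m)\ge c_\sigma(1+\beta/2)w_-L-o(L)$.

(c) $\int_{J_1}m_1=0$. The lemma applies to $J_1$ for $L^2/\omega\le\tau\le1/L$. By the second and third constraints, it applies to $J_4=(-d,3\delta)$ for $L^2/\omega\le\tau\le d/L$. Since $\mathcal N_J\ge\mathcal N_{J_1}+\mathcal N_{J_4}$, we get $I(m)\ge\frac32c_\sigma w_-L-o(L)$.

By \eqref{sigma}, each case contradicts \eqref{upper} for large $\omega$. So all three inequalities in \eqref{constr} are strict.

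\smallskip
\noindent{\it Step 4. Conclusion.}
It follows that $u$ is a local minimizer among equivariant maps in the strong $H^1_{\rm loc}$-topology. Hence its first variation vanishes for equivariant target variations and for flows of $G$-invariant vector fields. Both first variations are linear in the test field and do not change when the field is averaged over $G$. Therefore $u$ is weakly harmonic and stationary.

The first two assertions in \eqref{props} follow from \eqref{upper} and \eqref{phases}. Finally, suppose that $m_2\equiv0$. Then $|m_3|=\sin\psi$ throughout $D^+$, and \eqref{Ilower} gives
$$\int_{D^+}|\nabla m_1|\le\int_{D^+}|m_3|\,|\nabla m|\le CL/\omega .$$
By the Poincar\'e and trace inequalities in $W^{1,1}(D^+)$, the trace of $m_1$ is within $CL/\omega$ of a constant in $L^1(J)$. For large $\omega$ this contradicts $|S_\pm|\ge\delta/3$.
\end{proof}

\section{Smoothness of the vortex ring}

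We now show that the map just constructed has no singularities, and deduce Theorem \ref{thm1}. We use three known results, all for smooth domain metrics.

\begin{itemize}
\item[(R1)] (Evans \cite{E}, Bethuel \cite{B}.) A stationary harmonic map is smooth near every point $x$ at which $r^{2-n}E(u,B_r(x))\to0$ as $r\to0$.
\item[(R2)] (Hildebrandt--Kaul--Widman \cite{HKW}.) A weakly harmonic map with values in a compact subset of an open hemisphere is smooth.
\item[(R3)] (Lin \cite[\S1]{L2}.) Let $u$ be a stationary harmonic map on a Euclidean ball centered at $0$. Along a suitable sequence $r_k\to0$, the maps $u_k=u(r_k\,\cdot)$ converge weakly in $H^1_{\rm loc}$ to a weakly harmonic map $v$ that is homogeneous of degree zero, and
$$|\nabla u_k|^2dx\rightharpoonup\mu=|\nabla v|^2dx+\nu .$$
The measure $\mu$ satisfies $\mu(rA)=r^{n-2}\mu(A)$. For some $\epsilon_1>0$, the measure $\nu\ge0$ is supported in $\Sigma=\{x:\lim_{r\to0}r^{2-n}\mu(B_r(x))\ge\epsilon_1\}$, which is a closed set of locally finite $\mathcal H^{n-2}$-measure.
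\end{itemize}

\begin{theorem}\label{smooth}
If $\omega_0$ is large enough, depending only on $\eta$, then the map $u$ of Theorem \ref{exist} is smooth in $B_R$.
\end{theorem}

\begin{proof}
\noindent{\it Step 1. Principal orbits.}
Near a point with $w>0$, the scaled energy $r^{2-n}E(u,B_r(x))$ is at most a constant times the integral of $|\nabla m|^2+m_3^2$ over a planar disc of radius $Cr$. This tends to zero as $r\to0$, so (R1) applies.

\smallskip
\noindent{\it Step 2. Singular orbits other than the origin.}
These orbits lie in $\{\xi\ne0\}$. On the connected set $\{\xi>0\}$ we have $-\Delta u_2=|\nabla u|^2u_2\ge0$. By \eqref{props} and the weak Harnack inequality, $u_2$ is locally bounded below there by a positive constant. By (R2) and symmetry, $u$ is smooth on $\{\xi\ne0\}$. Testing the equation for $u_2$ with $\chi^2/u_2$ also gives
\begin{equation}\label{hardy}
\int|\nabla u|^2\chi^2\le\int|\nabla\chi|^2\qquad\text{for }\chi\in C_c^\infty(B_R\cap\{\xi\ne0\}).
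\end{equation}

\smallskip
\noindent{\it Step 3. No defect measure at the origin.}
The metric is Euclidean on $B_{1/10}$. By monotonicity and \eqref{props},
$$\Theta=\lim_{r\to0}r^{2-n}E(u,B_r)\le CL .$$
Take $v,\mu,\nu,\Sigma$ as in (R3), so that $\Theta=\mu(B_1)$. The set $\Sigma$ is invariant under $G$ and under dilations. The cone over a principal orbit has dimension $n-1$, so $\Sigma\subset\{w=0\}$.

By \eqref{hardy}, $\int\chi^2d\mu\le\int|\nabla\chi|^2$ for $\chi\in C_c^\infty(\{\xi\ne0\})$. The set $\{w=0\}\setminus\{0\}$ is a submanifold of codimension two in $\{\xi\ne0\}$. It has zero capacity and is therefore $\mu$-null. Also $\mu(\{0\})=0$. Hence $\nu=0$ and $\Theta=\int_{B_1}|\nabla v|^2$.

\smallskip
\noindent{\it Step 4. The tangent map is constant.}
The map $v$ is equivariant and homogeneous. It is therefore given by a profile $\bar m$ on the arc $\Gamma=Q\cap\{s^2+\xi^2=1\}$, with
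\begin{equation}\label{arc}
\int_\Gamma\big(|\bar m'|^2+\omega^2p\,\bar m_3^2\big)w\le CL .
\end{equation}
On $\Gamma$ we have $w\sqrt p\ge1$, and neither $pw$ nor $1/w$ is integrable. Thus \eqref{arc} gives $\inf|\bar m_3|=0$ and
$$\int_\Gamma|(\bar m_3^2)'|\le2\int_\Gamma|\bar m_3|\,|\bar m'|\,w\sqrt p\le CL/\omega .$$
For large $\omega$ it follows that $\bar m_3^2\le1/2$.

Since $v$ is weakly harmonic, $v_1\nabla v_2-v_2\nabla v_1$ is divergence free. This means that $w(\bar m_1\bar m_2'-\bar m_2\bar m_1')$ is constant on $\Gamma$. The constant is zero, by \eqref{arc} and $\int_\Gamma1/w=\infty$. So the nonvanishing vector $(\bar m_1,\bar m_2)$ has constant direction. Since $\bar m_2$ is odd, we conclude that $\bar m_2\equiv0$ and that $\bar m_1$ has a fixed strict sign.

Test $-\Delta v_1=|\nabla v|^2v_1$ with a radial function $\chi\ge0$. By homogeneity $\nabla v_1\cdot\nabla\chi=0$, so $\int|\nabla v|^2v_1\chi=0$. Hence $v$ is constant and $\Theta=0$. By (R1), $u$ is smooth at the origin.
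\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor1}]
For the theorem, apply Theorems \ref{exist} and \ref{smooth} with $R=\infty$ and $f=F$.

For the corollary, let $F$ and $u$ be the three-dimensional example with $\eta\le1/i$. Write $x=(\bar x,y)\in\R^3\times\R^{n-3}$, and put $f_i(x)=\rho F(\bar x/\rho)$ and $u_i(x)=u(\bar x/\rho)$. Then $u_i$ is harmonic for $g_{f_i}$, and
$$E(u_i,B_1)\le C\rho E(u),\qquad \osc_{B_{2\rho}}u_i\ge1 .$$
It remains to choose $\rho=\rho_i$ small.
\end{proof}

\section{Insertion into the round sphere}

In this section we place one vortex ring in a prescribed cap of $S^n$, without changing anything outside the cap.

Let $g_0$ be the round metric of $S^n$, let $h_0$ be the product metric of $N=S^n\times S^3$, and let $u_0=(\id,e_1):S^n\to N$. Fix $q\in S^n$. Near $q$, write the sphere as the graph of $f_0(x)=1-\sqrt{1-|x|^2}$. We identify $B_r$ with the corresponding cap, and we let $G$ act on $S^n$ by isometries fixing $q$. If $f=f_0$ outside a small ball, we regard $g_f$ as a metric on $S^n$. Norms of tensors refer to $g_0$ and $h_0$. Fix $0<r<1/10$ and put $B=B_{5r}$.

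\begin{theorem}\label{insert}
For all $k\in\mathbb N$ and $\epsilon>0$ there exist $f$, $\gamma$ and $u$ with the following properties.
\begin{itemize}
\item[(a)] $f\ge f_0$ is smooth and convex on $B$, equals $f_0$ outside $B_r$, and satisfies
$$\|f-f_0\|_{C^1}+\|g_f-g_0\|_{C^0}+\|g_f-g_0\|_{W^{1,1}}<\epsilon .$$
\item[(b)] $\gamma$ is a smooth symmetric $2$-tensor with compact support in $B\times S^3$, and $\|\gamma\|_{C^k}<\epsilon$.
\item[(c)] $u:(S^n,g_f)\to(N,h_0+\gamma)$ is a smooth harmonic map that equals $u_0$ outside $B_{3r}$ and maps $B$ into $B\times S^3$. It satisfies $\osc_Bu\ge1$ and $\|u-u_0\|_{H^1}<\epsilon$.
\item[(d)] The tensor $P=u^*(h_0+\gamma)-g_0$ satisfies $\|P\|_{L^1}<\epsilon$. If $n=4$, then $P=P'+P''$ with
$$\|g_f-g_0\|_{W^{1,1}}\|P'\|_{L^\infty}+\|g_f-g_0\|_{C^1}\|P''\|_{L^1}<\epsilon .$$
\end{itemize}
\end{theorem}

The cutoff errors will lie in the annulus $A_0=\{2r\le|x|\le3r\}$, where the metric is round. The next lemma removes their tangential part.

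\begin{lemma}\label{divlem}
For every smooth $G$-invariant $1$-form $\alpha$ supported in $A_0$, there is a smooth symmetric $2$-tensor $b$ supported in $A_0$ with
$$\dv_{g_0}b-\tfrac12\,d\tr_{g_0}b=\alpha .$$
It can be chosen to depend linearly and continuously on $\alpha$ in the $C^\infty$-topology.
\end{lemma}

\begin{proof}
It suffices to solve $\dv T=\alpha$ and to put $b=T-\frac1{n-2}(\tr T)g_0$. Write $g_0=d\varrho^2+\sin^2\!\varrho\;\bar g$, where $\bar g$ is the round metric of $S^{n-1}$. We seek $T=\phi\,\bar g+T_0$, where $T_0$ is a $\varrho$-dependent trace-free tensor on $S^{n-1}$. Then
$$\dv T=-\frac{(n-1)\cos\varrho}{\sin^3\varrho}\,\phi\,d\varrho+\frac1{\sin^2\varrho}\big(\bar d\phi+\dv_{\bar g}T_0\big),$$
where $\bar d$ is the differential on $S^{n-1}$. The radial component of $\alpha$ determines $\phi$. For each $\varrho$ it remains to solve $\dv_{\bar g}T_0=\alpha'$, with a $G$-invariant $1$-form $\alpha'$ on $S^{n-1}$.

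Take for $T_0$ the trace-free part of $\mathcal L_Y\bar g$. The resulting operator on vector fields $Y$ is elliptic and self-adjoint. Its kernel is the space of conformal Killing fields, which is $\mathfrak{so}(n)\oplus\R^n$ as a representation of $O(n)$. The group $G$ fixes no nonzero vector of $\R^n$. The $\mathbb T$-invariant elements of $\mathfrak{so}(n)$ form the Lie algebra of the maximal torus $\mathbb T$, and conjugation reverses them. So the kernel has no nonzero $G$-invariant element, and $\alpha'$ is orthogonal to it. We obtain $Y$ by applying the Green operator on each sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{insert}]
The construction has two parameters: $\eta\to0$, and $\rho$, which is small in terms of $\eta$. We take $\omega=\omega_0(\eta)$, and $F$ from Lemma \ref{model}. Put $A=\{3r/2\le|x|\le4r\}$.

\smallskip
\noindent{\it Step 1. The domain.}
The function $\mathcal M(a,b)=\frac12\big(a+b+\varphi_{\eta^2/2}(a-b)\big)$ is smooth, convex, and nondecreasing in each variable. It is at least $\max\{a,b\}$, with equality when $|a-b|\ge\eta^2/2$. For $\eta<r/4$ and $\rho<\eta/6$, put
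$$f(x)=\mathcal M\big(f_0(x),\ \eta^2+\rho F(x/\rho)\big).$$
This function is smooth, convex and $G$-invariant. Since $0\le F\le\eta|x|$ and $|x|^2/2\le f_0\le|x|^2$, we have
$$f=\eta^2+\rho F(\cdot/\rho)\ \text{ on }B_{3\rho},\qquad f=f_0\ \text{ outside }B_{4\eta}.$$
On $B_{4\eta}$ we have $|\nabla f|\le C\eta$. By convexity, $\int_{B_{4\eta}}|D^2f|\le C\int_{B_{4\eta}}\Delta f\le C\eta^n$. Thus (a) holds for small $\eta$, uniformly in $\rho$. Moreover,
\begin{equation}\label{C1}
\|g_f-g_0\|_{C^1}\le C(\eta)/\rho .
\end{equation}

\smallskip
\noindent{\it Step 2. The $S^3$-component.}
Apply Theorems \ref{exist} and \ref{smooth} to $\rho^{-1}f(\rho\,\cdot)$, and scale back. We obtain a smooth equivariant harmonic map $V:(B,g_f)\to S^3$ with $\osc_BV\ge1$ and
\begin{equation}\label{EV}
E(V,B)\le C(\eta)\rho^{n-2}.
\end{equation}
The metric is round outside $B_r$. By \eqref{schoen} and elliptic regularity, $\nabla V\to0$ in $C^\infty(A)$ as $\rho\to0$. By equivariance, the mean of $V$ over $A$ is a multiple of $e_1$. Changing the sign of $V_1$ if necessary, we conclude that $V\to e_1$ in $C^\infty(A)$ and in $H^1(B)$. We now choose $\rho=\rho(\eta)$ so small that these convergences hold as $\eta\to0$, and that, if $n=4$,
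\begin{equation}\label{force}
\|g_f-g_0\|_{C^1}\,E(V,B)\le\eta .
\end{equation}
The last requirement can be met by \eqref{C1} and \eqref{EV}.

\smallskip
\noindent{\it Step 3. The $S^n$-component.}
The cap $\overline B$ is a geodesic ball of radius less than $\pi/2$. By \cite{HKW}, there is a smooth harmonic map $U:(B,g_f)\to(\overline B,g_0)$ with $U=\id$ on $\partial B$ that minimizes energy among $\overline B$-valued maps with these boundary values. By J\"ager--Kaul \cite{JK}, it is the only harmonic map into $\overline B$ with these boundary values. In particular it is $G$-equivariant.

The metric $g_f$ has nonnegative Ricci curvature. For harmonic maps from such a domain into a ball of radius less than $\pi/2$ in a sphere, there is an interior gradient bound that depends only on $n$, on that radius, and on the distance to the boundary (Choi \cite{Choi}; see also \cite{ZZZ}). Hence
\begin{equation}\label{gradU}
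|\nabla U|\le C(r)\quad\text{on }B_{9r/2}.
\end{equation}
As $\eta\to0$, we have $g_f\to g_0$ uniformly. So the maps $U$ form a minimizing family for the energy of $g_0$, whose unique minimizer is the identity. Thus $U\to\id$ in $H^1(B)$. By \eqref{gradU} and elliptic regularity, the convergence is uniform on $B_{4r}$ and smooth on $A$.

\smallskip
\noindent{\it Step 4. Cutting off.}
Let $\chi$ be a fixed radial cutoff function, equal to $1$ on $B_{2r}$ and to $0$ outside $B_{3r}$. Define $u=(\tilde U,\tilde V):S^n\to N$ by normalizing the two components of $\chi\,(U,V)+(1-\chi)u_0$. For small $\eta$ this is a smooth equivariant map. As $\eta\to0$, it converges to $u_0$ in $H^1(S^n)$ and in $C^\infty(A)$, and $\tilde U\to\id$ uniformly on $S^n$. In particular, for small $\eta$ we have $\tilde U(B)\subset B$, the map $\tilde U|_A$ is a diffeomorphism onto its image, and
\begin{equation}\label{sep}
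\tilde U(S^n\setminus A)\cap\tilde U(A_0)=\emptyset .
\end{equation}
Let $\tau=(\tau_1,\tau_2)$ be the tension field of $u:(S^n,g_f)\to(N,h_0)$. It is supported in $A_0$ and tends to zero in $C^\infty$. The $1$-form $\alpha=\langle\tau,du\rangle$ is $G$-invariant.

\smallskip
\noindent{\it Step 5. Correcting the target.}
This step adapts \cite[Theorem 2.1]{JLY}. Let $b$ be given by Lemma \ref{divlem} for the form $-\alpha$. For $(y,v)\in\tilde U(A)\times S^3$, with $S^3\subset\R^4$, put
$$\Pi(y,v)=(\tilde U|_A)^{-1}(y),\qquad \Psi(y,v)=\frac{2\langle\tau_2(x),v\rangle}{|\nabla u|^2(x)}\ \text{ with }x=\Pi(y,v).$$
Here $|\nabla u|^2$ is computed with $h_0$, and it is close to $n$ on $A$. Define
$$\gamma=\Pi^*b+\Psi\,h_0 .$$
This tensor is supported in $\tilde U(A_0)\times S^3$. Extended by zero, it tends to zero in $C^\infty(N)$ as $\eta\to0$, which gives (b).

On $A$ we have $\Pi\circ u=\id$. We also have $\Psi\circ u=0$, because $\tau_2\perp\tilde V$. Consider a variation of $u$ whose velocity $\Xi$ is supported in the interior of $A$. The first variation of $\frac12E$ for the metric $h_0+\gamma$ is
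$$\int\Big(-\langle\tau,\Xi\rangle-\big(\dv b-\tfrac12d\tr b\big)(d\Pi\,\Xi)+\tfrac12|\nabla u|^2\,d\Psi(\Xi)\Big)\,dv_{g_0}.$$
If $\Xi=du(Y)$, the integrand equals $-\alpha(Y)+\alpha(Y)+0=0$. If $\Xi=(0,\Xi_2)$, it equals $-\langle\tau_2,\Xi_2\rangle+0+\langle\tau_2,\Xi_2\rangle=0$. Since $d\tilde U$ is invertible, these two kinds of vectors span the tangent space of $N$. So $u$ is harmonic in the interior of $A$. If $x\notin A_0$, then $\tau(x)=0$, and $\gamma$ vanishes near $u(x)$ by \eqref{sep} and the injectivity of $\tilde U|_A$. Thus $u$ is harmonic everywhere, and (c) holds for small $\eta$.

Finally, $P\to0$ in $L^1$, because $u\to u_0$ in $H^1$ and $\gamma\to0$ uniformly. Let $P''$ be the pullback by $V$ of the metric of $S^3$ on $B_{2r}$, and zero elsewhere. By \eqref{gradU}, $P'=P-P''$ is bounded by $C(r)$. Now (d) follows from Step 1 and \eqref{force}.
\end{proof}

\section{Prescribed singular sets}

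We conclude by performing the insertion of \S5 in infinitely many disjoint caps.

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $K$ is compact and has empty interior, there are distinct points $q_j\in S^n\setminus K$ whose set of accumulation points is exactly $K$. Choose caps $B^j$ centered at $q_j$, with radii tending to zero, whose closures are disjoint from each other and from $K$. Apply Theorem \ref{insert} in $B^j$, with $k=k_0+j$ and $\epsilon=\epsilon_j\le2^{-j}\epsilon_*$. Here $k_0$ is arbitrary, $\epsilon_*>0$ is small, and the $\epsilon_j$ will be further restricted in Step 3. Denote the resulting objects by $f_j,g_j,\gamma_j,u_j,P_j$.

\smallskip
\noindent{\it Step 1. The limit objects.}
Let $X$ be obtained from the standard embedding by replacing each cap $B^j$ with the graph of $f_j$. By (a), $X$ is the sum of the standard embedding and a series that converges in $C^1$ and has small norm. So $X$ is a $C^1$ embedding. The $j$-th replacement removes from the unit ball a subset of the convex hull of $B^j$ and leaves a convex body. These hulls are disjoint, so $X(S^n)$ is the boundary of the intersection of these convex bodies. Put
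$$g=g_0+\sum_j(g_j-g_0),\qquad h=h_0+\sum_j\gamma_j,\qquad u=u_0+\sum_j(u_j-u_0).$$
The first series converges in $C^0\cap W^{1,1}$ to the metric induced by $X$. The second converges in $C^\infty$, and $\|h-h_0\|_{C^{k_0}}\le C\epsilon_*$. The third converges in $H^1$.

\smallskip
\noindent{\it Step 2. Proof of {\rm(i)} and {\rm(ii)}.}
Let $g^{(m)},h^{(m)},u^{(m)}$ be the partial sums. The metric $g^{(m)}$ is that of a smooth convex hypersurface. The sets $B^j\times S^3$ are disjoint, and $u_j(B^j)\subset B^j\times S^3$. Hence $u^{(m)}$ is a smooth harmonic map from $(S^n,g^{(m)})$ to $(N,h^{(m)})$. This proves (ii). The weak harmonic map equation passes to the limit under strong $H^1$-convergence of the maps, uniform convergence of the domain metrics, and $C^1$-convergence of the target metrics. So $u$ is weakly harmonic.

The caps form a locally finite family in $S^n\setminus K$, so $X$ and $u$ are smooth there. Every neighborhood of a point of $K$ contains some $B^j$, on which $u$ is smooth and has oscillation at least one. This proves (i).

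\smallskip
\noindent{\it Step 3. Proof of {\rm(iii)}.}
Let $n=4$. Consider the tensor density $a=g^{-1}dv_g$, and write
$$a=\sum_{i\ge0}a_i,\qquad u^*h=\sum_{j\ge0}P_j,$$
where $a_0=g_0^{-1}dv_{g_0}$, $P_0=g_0$, and $a_i=g_i^{-1}dv_{g_i}-a_0$ for $i\ge1$. For $i\ge1$, the $C^0$-, $C^1$- and $W^{1,1}$-norms of $a_i$ are bounded by a constant times those of $g_i-g_0$. We choose the $\epsilon_j$ inductively so that
\begin{equation}\label{choice}
\epsilon_j\sum_{i<j}\big(\|a_i\|_{C^1}+\|P_i\|_{L^\infty}\big)\le2^{-j}.
\end{equation}
Let $\Phi_t$ be a smooth family of diffeomorphisms with $\Phi_0=\id$. A change of variables gives
$$E(u\circ\Phi_t)=\sum_{i,j\ge0}e_{ij}(t),\qquad e_{ij}(t)=\int_{S^n}\big\langle(\Phi_t)_*a_i,\,P_j\big\rangle .$$
Each $e_{ij}$ is a smooth function of $t$. For small $|t|$, the $t$-derivative of $(\Phi_t)_*a_i$ is bounded in $L^\infty$ by $C\|a_i\|_{C^1}$, and in $L^1$ by $C\|a_i\|_{W^{1,1}}$. Therefore
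$$|e_{ij}'|\le C\|a_i\|_{C^1}\,\epsilon_j\quad(i<j),\qquad |e_{ij}'|\le C\epsilon_i\,\|P_j\|_{L^\infty}\quad(i>j).$$
The splitting $P_j=P_j'+P_j''$ in (d) gives $|e_{jj}'|\le C\epsilon_j$ for $j\ge1$. By \eqref{choice}, the series $\sum e_{ij}'$ converges absolutely and uniformly near $t=0$. So $E(u\circ\Phi_t)$ is differentiable there, and
$$\frac{d}{dt}\Big|_{t=0}E(u\circ\Phi_t)=\lim_{m\to\infty}\sum_{i,j\le m}e_{ij}'(0).$$
The sum over $i,j\le m$ is the first variation of the energy of the smooth harmonic map $u^{(m)}$, for the metrics $g^{(m)}$ and $h^{(m)}$. It vanishes, and hence $u$ is stationary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Theorem \ref{thm2} to a compact set $K\subset S^4$ of positive measure and empty interior. Take the product of $(S^4,g)$ with a flat torus of dimension $n-4$, and extend $u$ constantly along the torus. The product metric is a uniform limit of smooth metrics of nonnegative sectional curvature, so it defines an Alexandrov space of nonnegative curvature. The extended map is a strong limit of smooth harmonic maps as in Step 2, so it is weakly harmonic. The bounds in Step 3 persist on the product, for arbitrary smooth families $\Phi_t$, so it is stationary. It is discontinuous at every point of the product of $K$ with the torus.
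\end{proof}

\end{document}
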